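# On the largest partial ovoids of Hermitian and orthogonal polar spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent of the size of the largest partial ovoids of Hermitian and orthogonal polar spaces of large characteristic, up to an error that tends to zero with the rank. For every prime power $q$, a partial ovoid of $\mathcal H(n,q^2)$ has at most $Cq^{n+\varepsilon_n}$ points, and a partial ovoid of a non-degenerate quadric of $\mathrm{PG}(n,q)$ has at most $Cq^{(n-1)/2+\varepsilon_n}$ points. Here $C$ is an absolute constant and $\varepsilon_n=Cn^{-1/20}$. For all fixed $n$ and $h$, and $q=p^h$, we construct partial ovoids of order $q^n$ and $q^{(n-1)/2}$, respectively.

*Mathematics Subject Classification (2020):* Primary 51E20. Secondary 05B25, 11B30.

## 1 Introduction

Let $\mathcal P$ be a finite classical polar space. A *partial ovoid* of $\mathcal P$ is a set of pairwise non-collinear points, and it is an *ovoid* if it meets every generator. We write $\alpha(\mathcal P)$ for the size of the largest partial ovoids of $\mathcal P$. It is at most the size that an ovoid would have, called the *ovoid number*.

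We consider the Hermitian polar spaces $\mathcal H(n,q^2)$ and the non-degenerate quadrics of $\mathrm{PG}(n,q)$, where $q=p^h$ and $p$ is prime. The ovoid number of $\mathcal H(n,q^2)$ is $q^n+1$ for $n$ odd and $q^{n+1}+1$ for $n$ even. Those of $\mathcal Q^+(n,q)$, $\mathcal Q(n,q)$ and $\mathcal Q^-(n,q)$ are $q^{(n-1)/2}+1$, $q^{n/2}+1$ and $q^{(n+1)/2}+1$. Thas [23] showed that elliptic quadrics and Hermitian spaces of even dimension have no ovoids if the rank is at least two. The bounds of De Beule, Klein, Metsch and Storme [9, 10] quantify this, but have the same order of magnitude as the ovoid number. The $p$-rank method [4, 18], see also [2, 3], gives
$$\alpha(\mathcal H(n,q^2))\le\binom{p+n-1}{n}^{2h}+1,\qquad \alpha(\mathcal Q)\le\binom{p+n-1}{n}^{h}+1 \tag{1.1}$$
for a non-degenerate quadric $\mathcal Q$ of $\mathrm{PG}(n,q)$. These bounds are strong when $p$ is small compared with $n$. For fixed $n$ and large $p$, neither they nor their known refinements lower the exponent of the ovoid number.

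The known examples are much smaller. Ceria, De Beule, Pavese and Smaldore [6] obtained partial ovoids of order $q^4$ in $\mathcal H(6,q^2)$ and of order $q^5$ in $\mathcal H(8,q^2)$, where the upper bounds have order $q^7$ and $q^9$. In $\mathcal H(4,q^2)$ the order $q^4$ is attained in characteristic $2$ and $3$. For $p\ge5$, the examples listed in [6] have order $q^{7/2}$ if $q$ is a square and $q^3$ otherwise.

In Section 3 we use positive definite lattices to construct partial ovoids of order $q^n$ in $\mathcal H(n,q^2)$, and of order $q^{(n-1)/2}$ in every non-degenerate quadric of $\mathrm{PG}(n,q)$, for all fixed $n$ and $h$. This settles the order of magnitude of $\alpha$ for Hermitian spaces of odd dimension and for hyperbolic quadrics.

In Section 5 we prove our main result, which shows that these examples are essentially optimal in large rank, whatever the type of the polar space. There is an absolute constant $C$ such that, for every $n$ and every $q$,
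$$\alpha(\mathcal H(n,q^2))\le Cq^{\,n+\varepsilon_n},\qquad \alpha(\mathcal Q)\le Cq^{\,(n-1)/2+\varepsilon_n},\qquad \varepsilon_n=Cn^{-1/20}.$$
Thus in large rank the ovoid number is too large by almost a factor $q$ for $\mathcal H(2r,q^2)$ and for elliptic quadrics, and by almost a factor $q^{1/2}$ for parabolic quadrics. The constant $C$ is not computed, and the bound gives nothing new in small rank.

The proof shows that half of the points of a large partial ovoid can be represented by a set of vectors with small sumset. If too many dilates of this set correlate with its Fourier transform, then the set is nearly invariant under a large subfield. The result of Section 4, whose bounds do not depend on the field, then produces two collinear points. Otherwise a fourth moment computation gives the bound. Tables 1 and 2 list the orders of magnitude for fixed $h$ and large $p$, with the new results in bold.

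| | lower bound | upper bound |
|---|---|---|
| $\mathcal H(n,q^2)$, $n$ odd | $\boldsymbol{q^n}$ | $q^n$ |
| $\mathcal H(n,q^2)$, $n$ even | $\boldsymbol{q^n}$ | $\boldsymbol{q^{n+\varepsilon_n}}$, previously $q^{n+1}$ |
| $\mathcal Q^+(n,q)$ | $\boldsymbol{q^{(n-1)/2}}$ | $q^{(n-1)/2}$ |
| $\mathcal Q(n,q)$ | $\boldsymbol{q^{(n-1)/2}}$ | $\boldsymbol{q^{(n-1)/2+\varepsilon_n}}$, previously $q^{n/2}$ |
| $\mathcal Q^-(n,q)$ | $\boldsymbol{q^{(n-1)/2}}$ | $\boldsymbol{q^{(n-1)/2+\varepsilon_n}}$, previously $q^{(n+1)/2}$ |

*Table 1: The largest partial ovoids in large rank.*

| | lower bound in [6] | new lower bound | upper bound [9] |
|---|---|---|---|
| $\mathcal H(4,q^2)$ | $q^3$ ($h$ odd), $q^{7/2}$ ($h$ even) | $\boldsymbol{q^4}$ | $q^5$ |
| $\mathcal H(6,q^2)$ | $q^4$ | $\boldsymbol{q^6}$ | $q^7$ |
| $\mathcal H(8,q^2)$ | $q^5$ | $\boldsymbol{q^8}$ | $q^9$ |

*Table 2: The largest partial ovoids of Hermitian spaces of small even dimension.*

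## 2 Preliminaries

Let $n\ge2$, and let $\beta$ be a non-degenerate form on $V=\mathbb K^{n+1}$, linear in the first argument. We treat two cases together.

- **(H)** $\mathbb K=\mathbb F_{q^2}$, $\bar a=a^q$, and $\beta$ is Hermitian.
- **(Q)** $\mathbb K=\mathbb F_q$ with $q$ odd, $\bar a=a$, and $\beta$ is symmetric.

Put
$$k=|\mathbb K|\ge3,\qquad M=|V|^{1/2},\qquad Q(x)=\beta(x,x)\in\mathbb F_q .$$
Then $M/q$ equals $q^n$ in case (H) and $q^{(n-1)/2}$ in case (Q). The ovoid number is at most $M+1$.

Call a set $S$ of non-zero vectors *ovoidal* if, for $x,y\in S$, we have $\beta(x,y)=0$ exactly when $x=y$. The ovoidal sets are the sets obtained by choosing one representative for each point of a partial ovoid.

**Lemma 2.1.** *Let $S$ be ovoidal, and let $U$ be an additive subgroup of $V$ with $\beta(U,U)=0$. Then every coset of $U$ contains at most $k$ vectors of $S$.*

*Proof.* Let $x,y\in S\cap(z+U)$. From $\beta(x-y,y-z)=0$ and $\beta(y,y)=0$ we get $\beta(x,y)=\beta(x,z)-\beta(y,z)$. Hence $x\mapsto\beta(x,z)$ is injective on $S\cap(z+U)$. ∎

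Fix a non-trivial additive character $\psi$ of $\mathbb F_q$, and put
$$\chi(x,y)=\psi\big(\beta(x,y)+\beta(y,x)\big).$$
This is a symmetric non-degenerate bicharacter of $V$. For $a\in\mathbb F_q$ we have
$$\psi(aQ(x+y))=\psi(aQ(x))\,\psi(aQ(y))\,\chi(x,ay). \tag{2.1}$$
For $a\ne0$, completing the square gives
$$\sum_{y\in V}\psi(aQ(y))\chi(z,y)=G_a\,\psi(-Q(z)/a),\qquad |G_a|=M. \tag{2.2}$$
The Fourier transform of $f:V\to\mathbb C$ is $\hat f(y)=\sum_xf(x)\chi(x,y)$. It satisfies $\sum|\hat f|^2=M^2\sum|f|^2$ and $\widehat{fg}=M^{-2}\,\hat f*\hat g$.

We write $\mathbb E$ for averages. For non-empty $A,B\subseteq V$, define the *bias*
$$b(A,B)=\max_{|f|,|g|\le1}\big|\mathbb E_{x\in A,\,y\in B}\,f(x)g(y)\chi(x,y)\big|=b(B,A).$$
Let $r_A(z)$ be the number of pairs $(a,a')\in A^2$ with $a-a'=z$. The *additive energy* of $A$ and $B$ is
$$E(A,B)=\sum_z r_A(z)r_B(z)=\sum_z|A\cap(z+B)|^2 .$$
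The second expression shows that
$$\max_z|A\cap(z+B)|\ge\frac{E(A,B)}{|A||B|}. \tag{2.3}$$

**Lemma 2.2.** *Let $S$ be a set of representatives of at least $2k$ points of a partial ovoid $\mathcal O$, and let $y$ represent a point of $\mathcal O$. Then*
$$\sum_{t\in\mathbb K^*}\mathbb E_{x\in S}\,\chi(x,ty)\le-\tfrac12 .$$
*In particular, $b(S,tS)\ge1/(2k)$ for some $t\in\mathbb K^*$.*

*Proof.* The sum $\sum_{t\in\mathbb K}\chi(x,ty)$ is $k$ if $\beta(x,y)=0$, and $0$ otherwise. At most one $x\in S$ is orthogonal to $y$, so the left-hand side is at most $k/|S|-1$. For the last claim, average over $y\in S$. ∎

**Lemma 2.3.** *If $b(A,P)\ge\gamma$ and $b(A',P)\ge\gamma$, then*
$$E(A,A)\ge\frac{\gamma^4|A|^4|P|}{M^2},\qquad E(A,A')\ge\frac{\gamma^8|A|^3|A'|^3|P|^4}{M^6\,|P+P|}.$$

*Proof.* Choose $f$ supported on $A$, with $|f|\le1$ and $\sum_{y\in P}|\hat f(y)|\ge\gamma|A||P|$. Put $u(z)=\sum_xf(x+z)\overline{f(x)}$. Then $\hat u=|\hat f|^2$ and $|u|\le r_A\le|A|$. By Hölder's inequality,
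$$\gamma^4|A|^4|P|\le\sum|\hat f|^4=M^2\sum|u|^2\le M^2E(A,A).$$
Also $\sum_{y\in P}\hat u(y)\ge\gamma^2|A|^2|P|$. Define $u'$ in the same way from $A'$. The function $\hat u*\hat u'$ is non-negative, and its sum over $P+P$ is at least $\gamma^4|A|^2|A'|^2|P|^2$. By the Cauchy–Schwarz inequality,
$$|A||A'|\,E(A,A')\ge\sum|uu'|^2=M^{-6}\sum(\hat u*\hat u')^2\ge\frac{\gamma^8|A|^4|A'|^4|P|^4}{M^6|P+P|}.$$
∎

We write $mP$ for the $m$-fold sumset when $m$ is a positive integer, and $tP$ for the dilate when $t$ is a scalar. Shannon entropy, with natural logarithms, is denoted by $H$. The following standard results hold in every abelian group.

- **Plünnecke–Ruzsa** [20, 22]. If $|A+B_i|\le K_i|A|$ for $i=1,\dots,m$, then $|B_1+\dots+B_m|\le K_1\cdots K_m|A|$ and $|B_1-B_1|\le K_1^2|A|$.
- **Balog–Szemerédi–Gowers** [22]. There is an absolute constant $c$ such that, if $K\ge2$ and $E(A,A)\ge|A|^3/K$, then some $P\subseteq A$ satisfies $|P|\ge K^{-c}|A|$ and $|P+P|\le K^c|P|$.
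- **Kaimanovich–Vershik** [16]. If $X,Y,Z$ are independent and take finitely many values, then $H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X)$.

We also use Chevalley's theorem: $g$ quadratic forms over a finite field in more than $2g$ variables have a common non-trivial zero.

## 3 Partial ovoids from positive definite lattices

Short lattice vectors reduced modulo $p$ were used by Conway, Kleidman and Wilson [7] to construct ovoids of $\mathcal Q^+(7,p)$. Lifting to characteristic zero also underlies the recent constructions of induced point–line matchings in [14, 19]. We need a version that covers quadratic forms of either determinant.

**Lemma 3.1.** *Let $p$ be odd, and let $Q_0$ be a non-degenerate quadratic form on $\mathbb F_p^d$. There is a set $A\subseteq\mathbb F_p^d$ with*
$$|A|\ge(d+2)^{-(d+2)/2}p^{d/2}$$
*such that $Q_0(x-y)\ne0$ for all distinct $x,y\in A$.*

*Proof.* We first find a lattice $\Lambda\subset\mathbb R^r$, with $d\le r\le d+2$ and covolume $p^{(r-d)/2}$, on which $\|x\|^2$ is integral, together with a homomorphism $\pi:\Lambda\to\mathbb F_p^d$ such that
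$$Q_0(\pi(x))\equiv\|x\|^2\pmod p .$$
The form $Q_0$ is determined up to isometry by its determinant modulo squares. If the determinant is a square, take $\Lambda=\mathbb Z^d$. Suppose it is a non-square.

If $p\equiv3\pmod4$, choose a non-zero $a\in\mathbb F_p^{d+2}$ with $a\cdot a=0$. The dot product induces a form of determinant $-1$ on $a^\perp/\langle a\rangle$, and this form is isometric to $Q_0$. Take for $\Lambda$ the preimage of $a^\perp$ in $\mathbb Z^{d+2}$, which has index $p$.

If $p\equiv1\pmod4$, Dirichlet's theorem gives a prime $\ell\equiv3\pmod4$ that is a non-square modulo $p$. By quadratic reciprocity, $-p$ is a square modulo $\ell$. So $\ell c-b^2=p$ for some integers $b,c$. The form
$$x_1^2+\dots+x_{d-1}^2+\ell u^2+2buv+cv^2$$
on $\mathbb Z^{d+1}$ is positive definite and has determinant $p$. Modulo $p$ it equals $x_1^2+\dots+x_{d-1}^2+\ell(u+bv/\ell)^2$. This gives the required $\Lambda$ and $\pi$.

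By averaging, some half-open cube of side $\sqrt{p/r}$ contains at least
$$(p/r)^{r/2}p^{-(r-d)/2}=r^{-r/2}p^{d/2}$$
points of $\Lambda$. Two distinct points $x,y$ among them satisfy $0<\|x-y\|^2<p$, so $Q_0(\pi(x)-\pi(y))\ne0$. In particular their images under $\pi$ are distinct, and these images form the set $A$. ∎

**Theorem 3.2.** *Let $q=p^h$ and $n\ge2$. Then*
$$\alpha(\mathcal H(n,q^2))\ge(2hn)^{-hn}\,q^n .$$
*If $\mathcal Q$ is a non-degenerate quadric of $\mathrm{PG}(n,q)$, then*
$$\alpha(\mathcal Q)\ge\big(h(n+1)\big)^{-h(n+1)/2}\,q^{(n-1)/2}.$$

*Proof.* For $p=2$ both right-hand sides are at most $1$, so let $p$ be odd. Splitting off a hyperbolic pair, write $V=\mathbb K\oplus V_0\oplus\mathbb K$, with
$$\beta\big((a,z,w),(a',z',w')\big)=a\bar w'+w\bar a'+\beta(z,z').$$
The form $\mathrm{Tr}_{\mathbb F_q/\mathbb F_p}\circ Q$ is non-degenerate on $V_0$, viewed as an $\mathbb F_p$-space. The dimension of this space is $d=2h(n-1)$ in case (H) and $d=h(n-1)$ in case (Q). Let $A\subseteq V_0$ be given by Lemma 3.1, and put
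$$S=\{(1,z,w)\mid z\in A,\ w+\bar w=-Q(z)\}.$$
Then $|S|=q|A|$ in case (H), and $|S|=|A|$ in case (Q).

For $x=(1,z,w)$ and $x'=(1,z',w')$ in $S$ we have $\beta(x,x')+\beta(x',x)=-Q(z-z')$. So $\beta(x,x')\ne0$ if $z\ne z'$. If $z=z'$, then $\beta(x,x')=w-w'$. Hence $S$ is ovoidal. The bounds follow because $d+2\le2hn$ in case (H) and $d+2\le h(n+1)$ in case (Q). ∎

**Corollary 3.3.** *For fixed $h$ and fixed odd $n$, we have $\alpha(\mathcal H(n,q^2))=\Theta(q^n)$ and $\alpha(\mathcal Q^+(n,q))=\Theta(q^{(n-1)/2})$.*

**Remark 3.4.** By (1.1), for large $n$ the constants in Theorem 3.2 cannot be replaced by constants depending on $n$ alone.

## 4 Dense affine subspaces in sumsets

We show that if a set is closed under scalars and has small sumset, then a bounded sumset of it contains a dense part of an affine subspace of large dimension. The theorems of Gowers, Green, Manners and Tao [12, 13] give much more over a fixed field, but their exponents depend on the characteristic. We need bounds that do not.

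The first lemma is an entropy version of the almost-periodicity results of Sanders [21] and Croot and Sisask [8]. Inequality (4.1) in its proof is a form of the fibring inequality of [12], and the operations $\pm$ are those of polar coding [1].

In this section $F$ is a finite field, and $P$ is a non-empty subset of a finite $F$-vector space such that
$$tP\subseteq P\ \text{ for all } t\in F,\qquad |P+P|\le K|P| .$$
In particular $0\in P$. For probability measures $\mu$ and $\nu$, put
$$\iota(\mu,\nu)=H(\mu*\nu)-H(\mu)\ge0,$$
and let $t\nu$ be the image of $\nu$ under multiplication by $t$.

**Lemma 4.1.** *Let $s\ge0$ be an integer and $m=2^{s+1}$. There are probability measures $\mu$ on $mP$ and $\nu$ on $P$ such that*
$$\mathbb E_{t\in F^*}\,\iota(\mu,t\nu)\le6(2/3)^s\log K,\qquad \max_z\nu(z)\le\frac{6K^{3m}}{|P|}.$$

*Proof.* By a *family* we mean a random probability measure taking finitely many values. For families, $H$ and $\iota$ denote expected values, and the families in a convolution are taken independent.

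Given a family $\boldsymbol\mu$, draw $\mu_1,\mu_2$ from it independently, and let $Y_1,Y_2$ be independent with laws $\mu_1,\mu_2$. Define $\boldsymbol\mu^+=\mu_1*\mu_2$. Define $\boldsymbol\mu^-$ to be the law of $Y_1$ conditioned on $Y_1+Y_2=u$, where $u$ is drawn from $\mu_1*\mu_2$. By the chain rule,
$$H(\boldsymbol\mu^+)+H(\boldsymbol\mu^-)=2H(\boldsymbol\mu).$$

Let $Z_1,Z_2$ arise in the same way from a second family $\boldsymbol\nu$, and put $\Sigma=Y_1+Y_2+Z_1+Z_2$. Once the four laws are fixed,
$$\begin{aligned}H(Y_1+Z_1)+H(Y_2+Z_2)&=H(\Sigma)+H(Y_1+Z_1\mid\Sigma)\\&\ge H(\Sigma)+H(Y_1+Z_1\mid Y_1+Y_2,\ Z_1+Z_2).\end{aligned}$$
Taking expectations and subtracting $2H(\boldsymbol\mu)$ gives
$$\iota(\boldsymbol\mu^+,\boldsymbol\nu^+)+\iota(\boldsymbol\mu^-,\boldsymbol\nu^-)\le2\,\iota(\boldsymbol\mu,\boldsymbol\nu). \tag{4.1}$$
By the Kaimanovich–Vershik inequality,
$$\iota(\boldsymbol\mu^+,\boldsymbol\nu^+)=\iota(\boldsymbol\mu^+,\boldsymbol\nu)+\iota(\boldsymbol\mu^+*\boldsymbol\nu,\boldsymbol\nu)\ge2\,\iota(\boldsymbol\mu^+*\boldsymbol\nu,\boldsymbol\nu).$$
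So for at least one of the two pairs $(\boldsymbol\mu^+*\boldsymbol\nu,\boldsymbol\nu)$ and $(\boldsymbol\mu^-,\boldsymbol\nu^-)$, the value of $\iota$ is at most $\frac23\iota(\boldsymbol\mu,\boldsymbol\nu)$.

Start with both families equal to the uniform measure on $P$, and pass $s$ times to such a pair. After $i$ steps the following hold.

1. The members of $\boldsymbol\mu$ are supported on $(2^{i+1}-1)P$, and those of $\boldsymbol\nu$ on $P$.
2. For each $t\in F^*$, the families $t\boldsymbol\nu$ and $\boldsymbol\nu$ have the same distribution.
3. $\iota(\boldsymbol\mu,\boldsymbol\nu)\le(2/3)^i\log K$.
4. $\log|P|-H(\boldsymbol\nu)\le(2^i-1)\log K$.

Properties 1 and 3 are immediate by induction. Property 2 holds because $\boldsymbol\nu$ changes only through the operation $-$, which commutes with dilations. Property 4 follows from
$$H(\boldsymbol\nu^-)=2H(\boldsymbol\nu)-H(\boldsymbol\nu^+)\ge2H(\boldsymbol\nu)-\log(K|P|).$$

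Take $i=s$. By properties 2 and 3, the expected value of $\mathbb E_{t\in F^*}\iota(\mu,t\nu)$ is at most $(2/3)^s\log K$. By Markov's inequality and property 4, there are members $\mu$ of $\boldsymbol\mu$ and $\nu_0$ of $\boldsymbol\nu$ with
$$\mathbb E_{t\in F^*}\,\iota(\mu,t\nu_0)\le3(2/3)^s\log K,\qquad \Delta:=\log|P|-H(\nu_0)\le3\cdot2^s\log K .$$

It remains to remove the heavy atoms of $\nu_0$. With respect to $\nu_0$, the function $\log(|P|\nu_0(z))$ has mean $\Delta$. Its negative part has mean at most $1/e$, since $x\log(1/x)\le1/e$. Hence the set where this function is at most $2\Delta+1$ has measure at least $1/2$. Let $\nu$ be $\nu_0$ conditioned on that set. Then
$$\nu(z)\le\frac{2e^{2\Delta+1}}{|P|}\le\frac{6K^{3m}}{|P|}.$$
By concavity of entropy, $\iota(\mu,t\nu)\le2\,\iota(\mu,t\nu_0)$ for every $t$. ∎

**Proposition 4.2.** *Let $0<\theta\le1$. There is a positive integer $m\le144\,\theta^{-2}$ with the following property. If $j\ge1$ and*
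$$|P|\ge12\,|F|^jK^{3m+\theta j},$$
*then some affine subspace $L$ of dimension $j$ satisfies $|L\cap mP|\ge\frac12K^{-\theta j}|L|$.*

*Proof.* Let $s$ be least with $6(2/3)^s\le\theta$. Then $m=2^{s+1}\le144\,\theta^{-2}$. Take $\mu$ and $\nu$ from Lemma 4.1, and let $Y,Z$ be independent with these laws. Put $f=\sqrt\mu$, so that $\|f\|_2=1$.

Fix $t\in F^*$ and put $\rho=\mu*t\nu$. By the inequalities of Cauchy–Schwarz and Jensen,
$$\big\|\mathbb E_Z f(\cdot-tZ)\big\|_2\ge\sum_u\sqrt{\rho(u)}\;\mathbb E_Z\sqrt{\mu(u-tZ)}=\mathbb E\sqrt{\frac{\rho(Y+tZ)}{\mu(Y)}}\ge e^{-\iota(\mu,t\nu)/2}.$$
Let $v$ be the difference of two independent copies of $Z$. Squaring gives
$$\mathbb E_v\langle f,f(\cdot-tv)\rangle\ge e^{-\iota(\mu,t\nu)} .$$
For $t=0$ the left-hand side is $1$. For a subspace $U$, let $\Pi_U$ be the operator that averages a function over the cosets of $U$. Averaging over $t\in F$ and applying Jensen's inequality again, we obtain
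$$\mathbb E_v\langle f,\Pi_{Fv}f\rangle\ge K^{-\theta}.$$

By Parseval's identity there is a probability measure $w$ on the additive characters $\xi$ such that, for every subspace $U$, the number $\langle f,\Pi_Uf\rangle$ is the $w$-measure of the set of characters trivial on $U$. Let $\pi(\xi)$ be the probability that $\xi$ is trivial on $Fv$. If $v_1,\dots,v_j$ are independent copies of $v$ and $U$ is their span, then
$$\mathbb E\,\langle f,\Pi_Uf\rangle=\sum_\xi w(\xi)\pi(\xi)^j\ge\Big(\sum_\xi w(\xi)\pi(\xi)\Big)^j\ge K^{-\theta j}.$$

No value of $v$ has probability greater than $6K^{3m}/|P|$. So $v_1,\dots,v_j$ are linearly dependent with probability at most
$$(1+|F|+\dots+|F|^{j-1})\frac{6K^{3m}}{|P|}\le\tfrac12K^{-\theta j}.$$
Since $\langle f,\Pi_Uf\rangle\le1$, there is a subspace $U$ of dimension $j$ with $\langle f,\Pi_Uf\rangle\ge\frac12K^{-\theta j}$. Finally $f$ is supported on $mP$. With $L$ running over the cosets of $U$, the Cauchy–Schwarz inequality gives
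$$\langle f,\Pi_Uf\rangle=\frac1{|U|}\sum_L\Big(\sum_{x\in L}f(x)\Big)^2\le\max_L\frac{|L\cap mP|}{|L|}.$$
∎

## 5 Upper bounds on partial ovoids

We return to the setting of Section 2. The notation $X\lesssim Y$ means that $X\le k^cY$ for an absolute constant $c$. As $k\ge3$, it absorbs absolute multiplicative constants. All constants implied by $O(\cdot)$ are absolute as well.

We assume that $n\ge n_0$, where $n_0$ is a sufficiently large absolute constant. Since $M/q\ge k^{(n-1)/2}$, every set of size $\gtrsim M$ that occurs below has at least $2k$ elements, as required in Lemma 2.2.

### 5.1 Representatives with small sumset

**Lemma 5.1.** *Let $\mathcal O$ be a partial ovoid with $|\mathcal O|\ge M/q$. There is an ovoidal set $S$ representing at least half of the points of $\mathcal O$ such that $|S+S|\lesssim|S|$.*

*Proof.* Put $N=|\mathcal O|$, so that $N\gtrsim M$. Let $S_0$ be any set of representatives of $\mathcal O$. By Lemma 2.2, $b(S_0,tS_0)\ge1/(2k)$ for some $t\ne0$. Hence $E(S_0,S_0)\gtrsim N^3$ by Lemma 2.3. The Balog–Szemerédi–Gowers theorem gives $P\subseteq S_0$ with
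$$|P|\gtrsim N,\qquad |P+P|\lesssim|P| .$$

We now choose the representatives again, using $P$. By Lemma 2.2, every point of $\mathcal O$ has a representative $y$ with
$$|\mathbb E_{x\in P}\,\chi(x,y)|\ge\frac1{2k}.$$
Let $S_1$ consist of one such representative for each point. Then $b(A,P)\ge1/(2k)$ for every non-empty $A\subseteq S_1$. Lemma 2.2 also gives $t_0\ne0$ with $b(t_0P,P)\ge1/(2k)$.

Suppose $A\subseteq S_1$ and $|A|\ge N/2$. By Lemma 2.3 we have $E(A,t_0P)\gtrsim N^3$. By (2.3), some translate of $t_0P$ contains $\gtrsim N$ elements of $A$. Start with $A=S_1$, and remove such a subset repeatedly until fewer than $N/2$ vectors remain. The number of rounds is $\lesssim1$.

The removed vectors form an ovoidal set $S$ with $|S|\ge N/2$, covered by $\lesssim1$ translates of $t_0P$. Therefore $|S+S|\lesssim|P+P|\lesssim|S|$. ∎

### 5.2 Scalars that nearly preserve an ovoidal set

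For a non-empty set $S\subseteq V$ and $t\in\mathbb K$, put
$$\lambda(t)=\log_k\frac{|S+tS|}{|S|},\qquad T_\tau=\{t\in\mathbb K\mid\lambda(t)\le\tau\}.$$
The next lemma uses a standard argument from sum–product theory [5, 11].

**Lemma 5.2.** *Let $\tau\ge\lambda(1)$ and $0<\epsilon\le1$. If $|T_\tau|\ge k^\epsilon$, then $T_{10\tau\epsilon^{-5}}$ contains a subfield of $\mathbb K$ with at least $k^\epsilon$ elements.*

*Proof.* Clearly $\lambda(1/t)=\lambda(t)$ for $t\ne0$. The Plünnecke–Ruzsa inequalities give
$$\lambda(st)\le\lambda(s)+\lambda(t),\qquad \lambda(s+t)\le\lambda(1)+\lambda(s)+\lambda(t),\qquad \lambda(-1)\le2\lambda(1).$$
For the first, with $s\ne0$, take $A=sS$ and the summands $S$ and $stS$. For the second, take $A=S$ and the summands $S$, $sS$ and $tS$.

Note that $0,1\in T_\tau$. Consider
$$D=\Big\{\frac{a-b}{c-d}\ \Big|\ a,b,c,d\in T_\tau,\ c\ne d\Big\}.$$
The inequalities above give $T_\tau\subseteq D\subseteq T_{10\tau}$. If $D$ is closed under addition and multiplication, it is a subfield. Otherwise some sum or product $\xi$ of two elements of $D$ lies outside $D$, and $\lambda(\xi)\le21\tau$. The map $(a,b)\mapsto a+\xi b$ is then injective on $T_\tau\times T_\tau$, and its image lies in $T_{24\tau}$. So $|T_{24\tau}|\ge|T_\tau|^2$.

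In this second case, replace $\tau$ by $24\tau$ and repeat. The size can be squared at most $\log_2(1/\epsilon)$ times, and $24^{\log_2(1/\epsilon)}\le\epsilon^{-5}$. ∎

**Lemma 5.3.** *Let $S$ be ovoidal, let $F$ be a subfield of $\mathbb F_q$, and put $g=[\mathbb K:F]$. Suppose that $\tau$ is a positive integer with $F\subseteq T_{\tau-1}$. Then $|S|\le k^{O(g^5\tau^3)}$.*

*Proof.* Put $P=\bigcup_{t\in F}tS$. Then $S\subseteq P$ and $|S+P|\le|F|\,k^{\tau-1}|S|\le k^\tau|S|$. By the Plünnecke–Ruzsa inequality,
$$|iP|\le k^{i\tau}|S|\qquad\text{for all } i\ge1. \tag{5.1}$$
So Section 4 applies to $P$, with $K=k^{2\tau}$. Take $\theta=1/(12g^2\tau)$, and let $m=O(g^4\tau^2)$ be given by Proposition 4.2. Put
$$j_0=2g(2m\tau+2),\qquad j=3gj_0 .$$
As $|F|=k^{1/g}$, we have $K^{\theta j}=|F|^{j_0/2}$ and
$$12\,|F|^jK^{3m+\theta j}=k^{O(g^5\tau^3)}.$$
Suppose that $|S|$ is at least this number. Then there is a coset $L$ of a $j$-dimensional $F$-subspace $U$ such that
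$$|L\cap mP|\ge\tfrac12|F|^{-j_0/2}|L| .$$

We construct a $j_0$-dimensional $F$-subspace $U_0\subseteq U$ with $\beta(U_0,U_0)=0$, by the usual greedy argument (compare [17]). The form $\beta$ is $F$-bilinear, because $F\subseteq\mathbb F_q$. Suppose a totally isotropic $U'\subseteq U$ of dimension $i<j_0$ has been found. The vectors of $U$ orthogonal to $U'$ form a subspace of dimension at least $j-gi$. A complement of $U'$ in this subspace has dimension at least $j-(g+1)i>2g$. On that complement, the equation $Q(v)=0$ is a system of at most $g$ quadratic equations over $F$. Chevalley's theorem gives a non-zero solution $v$, and $U'+Fv$ is again totally isotropic.

By averaging, $L$ contains a coset $L_0$ of $U_0$ such that $W=L_0\cap mP$ satisfies
$$|W|\ge\tfrac12|F|^{j_0/2}=\tfrac12k^{2m\tau+2}.$$
By Lemma 2.1, a vector can be written as $x+w$, with $x\in S$ and $w\in W$, in at most $k$ ways. Hence, by (5.1),
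$$|S||W|\le k\,|S+W|\le k\,|(m+1)P|\le k^{2m\tau+1}|S| .$$
Since $k\ge3$, the two bounds on $|W|$ contradict each other. ∎

For an ovoidal set $S$ with $|S|\ge2k$, define
$$R(S)=\{t\in\mathbb K^*\mid b(S,tS)\ge k^{-3}\}.$$
By Lemma 2.2 this set is not empty.

**Proposition 5.4.** *If $S$ is given by Lemma 5.1, then $|R(S)|\le k^{O(n^{-1/20})}$.*

*Proof.* Fix $t_0\in R(S)$, and let $t\in R(S)$. We have $|S|\gtrsim M$ and $|S+S|\lesssim|S|$. So Lemma 2.3, with $P=S$, gives $E(tS,t_0S)\gtrsim|S|^3$. By (2.3), there is a vector $z$ such that $W=tS\cap(z+t_0S)$ has $\gtrsim|S|$ elements. Both $W+tS$ and $W+t_0S$ have at most $|S+S|$ elements. By the Plünnecke–Ruzsa inequality,
$$|tS+t_0S|\le\frac{|S+S|^2}{|W|}\lesssim|S| .$$
Thus $t_0^{-1}R(S)\subseteq T_\tau$ for an absolute constant $\tau\ge\lambda(1)$.

Write $|R(S)|=k^\epsilon$. We may assume that $\epsilon>0$. By Lemma 5.2, there is a subfield $F_1$ with $|F_1|\ge k^\epsilon$ on which $\lambda=O(\epsilon^{-5})$. The field $F=F_1\cap\mathbb F_q$ has index at most $2$ in $F_1$, so $[\mathbb K:F]\le2/\epsilon$. Lemma 5.3 now gives
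$$k^{(n-3)/2}\le\frac M{2q}\le|S|\le k^{O(\epsilon^{-20})}.$$
Hence $\epsilon=O(n^{-1/20})$. ∎

### 5.3 Partial ovoids of $\mathcal H(n,q^2)$ and of the quadrics of $\mathrm{PG}(n,q)$

The last lemma uses the fact that an ovoidal set lies on the cone $Q=0$. The cone is handled by Gauss sums, as in work on the distance problem over finite fields [15].

**Lemma 5.5.** *Let $S$ be ovoidal with $|S|\ge2k$, and put $r=|R(S)|$. Then $|S|\le1536\,r^5M/q$.*

*Proof.* Put $\phi(y)=\mathbb E_{x\in S}\,\chi(x,y)$. We estimate
$$\Phi=\sum_{y\in V,\ Q(y)=0}|\phi(y)|^4$$
from both sides.

By Lemma 2.2, $\sum_{t\ne0}\mathbb E_{y\in S}\,\phi(ty)\le-1/2$. The terms with $t\notin R(S)$ contribute at most $k^{-2}\le1/9$ in absolute value. So $|\mathbb E_{y\in S}\,\phi(ty)|\ge1/(4r)$ for some $t\ne0$. Since $Q$ vanishes on $tS$, Hölder's inequality gives
$$\Phi\ge\frac{|S|}{(4r)^4}. \tag{5.2}$$

Let $x_1,\dots,x_4$ be independent and uniform in $S$, and put $z=x_1+x_2-x_3-x_4$. Then $|\phi(y)|^4=\mathbb E\,\chi(z,y)$. Expanding the condition $Q(y)=0$ in characters and using (2.2), we get
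$$\Phi=\frac{M^2}q\Pr(z=0)+\frac1q\sum_{a\in\mathbb F_q^*}G_a\,\mathbb E\,\psi(-Q(z)/a). \tag{5.3}$$
Fix $w\in V$ and $a\in\mathbb F_q^*$. By (2.1), the function $\psi(aQ(x_1+x_2+w))$ is the product of $\chi(x_1,ax_2)$, a function of $x_1$ and a function of $x_2$, each of modulus $1$. Therefore
$$\sum_{a\in\mathbb F_q^*}\big|\mathbb E_{x_1,x_2}\,\psi(aQ(x_1+x_2+w))\big|\le\sum_{a\in\mathbb F_q^*}b(S,aS)\le r+1. \tag{5.4}$$
With $w=-x_3-x_4$, this shows that the second term of (5.3) has absolute value at most $(r+1)M/q$. With $w=-x_3$, it shows that
$$\Pr\big(Q(x_1+x_2-x_3)=0\big)\le\frac{r+2}q .$$
If $z=0$, then $x_1+x_2-x_3=x_4$ is a zero of $Q$, and $x_4$ is determined by $x_1,x_2,x_3$. Hence $\Pr(z=0)\le(r+2)/(q|S|)$.

Put $u=q|S|/M$. Comparing (5.2) and (5.3) gives
$$u\le(4r)^4(r+2)(1+1/u).$$
So either $u<1$, or $u\le256r^4\cdot3r\cdot2=1536\,r^5$. ∎

**Theorem 5.6.** *There is an absolute constant $C$ such that the following hold for every $n\ge2$ and every prime power $q$.*

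1. *A partial ovoid of $\mathcal H(n,q^2)$ has at most $Cq^{\,n+Cn^{-1/20}}$ points.*
2. *A partial ovoid of a non-degenerate quadric of $\mathrm{PG}(n,q)$ has at most $Cq^{\,(n-1)/2+Cn^{-1/20}}$ points.*

*Proof.* For $n<n_0$ the claims follow from the ovoid number, provided $C\ge2$ and $Cn_0^{-1/20}\ge1$. For quadrics with $q$ even and $n\ge n_0$, the bound (1.1) equals $q^{\log_2(n+1)}+1$, which is stronger.

In the remaining cases the setting of this section applies. Let $\mathcal O$ be a partial ovoid. We may assume that $|\mathcal O|\ge M/q$. With $S$ as in Lemma 5.1, Lemma 5.5 and Proposition 5.4 give
$$|\mathcal O|\le2|S|\le3072\,|R(S)|^5\,\frac Mq\le3072\,k^{O(n^{-1/20})}\,\frac Mq .$$
The result follows, since $k\le q^2$. ∎

Together with Theorem 3.2, this determines the exponents in large rank.

**Corollary 5.7.** *Fix $n$ and $h$, and let $q=p^h$ with $p\to\infty$. Then, for every non-degenerate quadric $\mathcal Q$ of $\mathrm{PG}(n,q)$,*
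$$n-o(1)\le\log_q\alpha(\mathcal H(n,q^2))\le n+Cn^{-1/20}+o(1),$$
$$\frac{n-1}2-o(1)\le\log_q\alpha(\mathcal Q)\le\frac{n-1}2+Cn^{-1/20}+o(1).$$

**Remark 5.8.** Let $Q_0$ be a non-degenerate quadratic form on $\mathbb F_q^d$, with $q$ odd. As in the proof of Theorem 3.2, a set with no two distinct points at distance $Q_0(x-y)=0$ gives a partial ovoid of a quadric of $\mathrm{PG}(d+1,q)$. Such a set therefore has at most $Cq^{d/2+Cd^{-1/20}}$ points, whatever the parity of $d$ and the type of $Q_0$. By Lemma 3.1, the term $d/2$ cannot be lowered.

**Problem 5.9.** Is $\alpha(\mathcal H(n,q^2))=O(q^n)$ for every fixed even $n\ge4$? In particular, is $q^4$ the correct order of magnitude in $\mathcal H(4,q^2)$?

**Problem 5.10.** The factor $1/q$ in Lemma 5.5 comes from the equation $Q=0$, which is vacuous in a symplectic space. Is $\alpha(\mathcal W(2n-1,p))=o(p^n)$ for fixed large $n$, as the prime $p$ tends to infinity?

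## References

[1] E. Arıkan, Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels, *IEEE Trans. Inform. Theory* 55 (2009), 3051–3073.

[2] O. Arslan, P. Sin, Some simple modules for classical groups and $p$-ranks of orthogonal and Hermitian geometries, *J. Algebra* 327 (2011), 141–169.

[3] J. Bamberg, A. Bishnoi, F. Ihringer, A. Ravi, New bounds and constructions for large partial $m$-ovoids and related structures, arXiv:2406.03043.

[4] A. Blokhuis, G. E. Moorhouse, Some $p$-ranks related to orthogonal spaces, *J. Algebraic Combin.* 4 (1995), 295–316.

[5] J. Bourgain, N. Katz, T. Tao, A sum-product estimate in finite fields, and applications, *Geom. Funct. Anal.* 14 (2004), 27–57.

[6] M. Ceria, J. De Beule, F. Pavese, V. Smaldore, On large partial ovoids of symplectic and Hermitian polar spaces, arXiv:2203.04553.

[7] J. H. Conway, P. B. Kleidman, R. A. Wilson, New families of ovoids in $O_8^+$, *Geom. Dedicata* 26 (1988), 157–170.

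[8] E. Croot, O. Sisask, A probabilistic technique for finding almost-periods of convolutions, *Geom. Funct. Anal.* 20 (2010), 1367–1396.

[9] J. De Beule, A. Klein, K. Metsch, L. Storme, Partial ovoids and partial spreads in Hermitian polar spaces, *Des. Codes Cryptogr.* 47 (2008), 21–34.

[10] J. De Beule, A. Klein, K. Metsch, L. Storme, Partial ovoids and partial spreads in symplectic and orthogonal polar spaces, *European J. Combin.* 29 (2008), 1280–1297.

[11] A. A. Glibichuk, S. V. Konyagin, Additive properties of product sets in fields of prime order, in *Additive Combinatorics*, CRM Proc. Lecture Notes 43, Amer. Math. Soc., 2007, 279–286.

[12] W. T. Gowers, B. Green, F. Manners, T. Tao, On a conjecture of Marton, *Ann. of Math.* 201 (2025), 515–549.

[13] W. T. Gowers, B. Green, F. Manners, T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

[14] Z. Hunter, C. Pohoata, J. Verstraete, S. Zhang, Large point-line matchings and small Nikodym sets, arXiv:2601.19879.

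[15] A. Iosevich, M. Rudnev, Erdős distance problem in vector spaces over finite fields, *Trans. Amer. Math. Soc.* 359 (2007), 6127–6142.

[16] V. A. Kaimanovich, A. M. Vershik, Random walks on discrete groups: boundary and entropy, *Ann. Probab.* 11 (1983), 457–490.

[17] D. B. Leep, W. M. Schmidt, Systems of homogeneous equations, *Invent. Math.* 71 (1983), 539–549.

[18] G. E. Moorhouse, Some $p$-ranks related to Hermitian varieties, *J. Statist. Plann. Inference* 56 (1996), 229–241.

[19] C. Pohoata, The sharp exponent for the minimal distance problem, arXiv:2607.20422.

[20] I. Z. Ruzsa, An application of graph theory to additive number theory, *Scientia, Ser. A* 3 (1989), 97–109.

[21] T. Sanders, On a nonabelian Balog–Szemerédi-type lemma, *J. Aust. Math. Soc.* 89 (2010), 127–132.

[22] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

[23] J. A. Thas, Ovoids and spreads of finite classical polar spaces, *Geom. Dedicata* 10 (1981), 135–143.
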